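\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
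\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Rank one twists along a quadratic polynomial]{A positive proportion of rank one twists along a quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic newform with trivial character and let $Q$ be an irreducible quadratic polynomial. Suppose that the twist of $f$ by $Q(t)$ has root number $-1$ for one rational $t$. We prove that the twisted $L$-function has a simple central zero for a positive proportion of all rational $t$, ordered by height. Consequently, a positive proportion of the fibres of the elliptic surface $Q(t)y^2=g(x)$ have rank one, provided that one fibre has root number $-1$. Earlier work on these families produced infinitely many such fibres.
\end{abstract}

\maketitle

\section{Introduction}

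In a natural family of $L$-functions, most members are expected to vanish at the central point to the lowest order that the functional equation permits. For elliptic curves over $\bQ$ this has direct consequences for rational points. By Gross--Zagier \cite{GZ} and Kolyvagin \cite{Kol}, a curve whose $L$-function has a simple central zero has rank one and finite Tate--Shafarevich group.

The best understood family is that of all quadratic twists. Let $f$ be a holomorphic newform of even weight $\kappa$, level $q$ and trivial character. For $d\in\bQ^\times$ let $f_d$ be the newform attached to the twist of $f$ by the character of $\bQ(\sqrt d)$. Bump--Friedberg--Hoffstein \cite{BFH} and Murty--Murty \cite{MM} found infinitely many twists with a simple central zero, and Perelli--Pomyka{\l}a \cite{PP} gave a quantitative version for elliptic curves. Goldfeld's conjecture, that analytic ranks zero and one each have density $1/2$ among the twists of an elliptic curve, is proved in the recent preprint \cite{O1}, which builds on Smith \cite{Smi}. The companion paper \cite{O2} determines the mean analytic rank.

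Less is known when $d$ runs through the values of a polynomial. Let $Q\in\bZ[t]$ be quadratic and irreducible over $\bQ$, and let $E:y^2=g(x)$ be an elliptic curve. The twists
\[
E_t:\ Q(t)y^2=g(x),\qquad t\in\bQ,
\]
are the fibres of an elliptic fibration on a Ch\^atelet surface. The twisting integers are values of an irreducible binary quadratic form. They have density zero, so density theorems for the full family say nothing about them.

Geometric methods produce fibres of positive rank from curves on the surface; see Rohrlich \cite{Roh}, Koll\'ar--Mella \cite{KM} and Loughran--Salgado \cite{LS}. They do not give a positive proportion of the fibres. The analytic study of these families was begun by Munshi, who evaluated first moments of high derivatives \cite{Mu1}, and of the first derivative for CM curves \cite{Mu2}. After Li \cite{Li} proved a sharp mean square bound for quadratic twists, Huang and Wei \cite{HW} evaluated the first moment of $L'(1/2,f_d)$ weighted by the ideal counting function of an imaginary quadratic field, under some conditions on the level and the field. Hamdar and Sabuncu \cite{HS} obtained infinitely many rank one twists by sums of two squares; see also Wei and Zhai \cite{WZ}. A first moment without a mollifier is dominated by a sparse set of large values, and it does not yield a positive proportion.

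We prove that the root number is the only obstruction to a positive proportion. The height of a fraction $u/v$ in lowest terms is $\operatorname{ht}(u/v)=\max(|u|,|v|)$, so there are $\asymp B^2$ rational numbers of height at most $B$.

\begin{thm}\label{thm.main}
Let $f$ and $Q$ be as above, and let $t_0\in\bQ$ be such that $f_{Q(t_0)}$ has root number $-1$. Let $\cV$ be a neighbourhood of $t_0$ in a product of finitely many completions of $\bQ$. Then there is $c>0$ such that, for all large $B$,
\[
\#\Big\{t\in\bQ\cap\cV:\ \operatorname{ht}(t)\le B,\ \operatorname*{ord}_{s=1/2}L(s,f_{Q(t)})=1\Big\}\ge cB^2 .
\]
\end{thm}

The hypothesis is clearly necessary. It always holds for some $t_0$ when $Q$ has positive discriminant. Indeed, fix $t_1$ and choose $t$ so that $Q(t)/Q(t_1)$ is negative, but is a square in $\bQ_p$ for $p=2$ and for all $p$ dividing the level of $f_{Q(t_1)}$. Then $f_{Q(t)}$ and $f_{Q(t_1)}$ have opposite root numbers. By modularity \cite{BCDT} and \cite{GZ,Kol} we obtain the following.

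\begin{cor}
Let $E/\bQ$ be any elliptic curve. Suppose that $Q$ has positive discriminant, or more generally that some $E_t$ has root number $-1$. Then for a set of $t\in\bQ$ of positive lower density, ordered by height, $E_t(\bQ)$ has rank one and the Tate--Shafarevich group of $E_t$ is finite.
\end{cor}

There is no condition on the conductor or the torsion of $E$. The constant $c$ is very small, and we do not reach the expected density. The method gives no corresponding result in rank zero.

\subsection{Idea of Proof}
The twisting integers $m$ have size $X=B^2$. Put $N=\log X$. The approximate functional equation reads, roughly,
\[
\frac{L'(1/2,f_m)}{2N}\approx\sum_{n\le X}\frac{\lambda(n)}{\sqrt n}\leg mn\frac{\log(X/n)}{N}.
\]
Its length is already the largest for which second moments are available. There is no room for a mollifier, or for a sieve that detects the values of $Q$.

We cut the sum into pieces with $\log(X/n)\asymp H$. Such a piece carries the factor $H/N$, and it leaves room to mollify and to sieve with the primes up to about $e^H$. For typical $m$, the remaining primes cost $(N/H)^{1/2}$ in the mollifier. They also contribute $(N/H)^{\log2}$ to the number of representations of $m$, and Cauchy--Schwarz costs the square root of this. Since
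\[
\frac12+\frac{\log2}{2}<1,
\]
the pieces with $H/N$ small are negligible for most $m$.

The pieces with $H\gg 2^{-J}N$ have a computable first moment. That moment comes from a set whose measure tends to zero with $2^{-J}$, and this set might lie among the exceptions just allowed. To prevent this we choose $K$ much larger than $J$. We mollify only the primes with $\log p$ below about $2^{-K}N$, and we \emph{amplify} those between the scales $2^{-K}N$ and $2^{-J}N$. The intermediate pieces are then small in mean, with no exceptional set, and the exceptional set of the remaining pieces shrinks as $K$ grows.

Several ingredients come from earlier work. Progressively shorter mollifiers for the later pieces, compared with one another outside a small set, are used in \cite{O2} for high derivatives in the full family. Mollifiers modelled on Euler products are used in \cite{RS}. Section \ref{sec.second} is a version, for arbitrary level and with a twist, of Li's argument \cite{Li}, which builds on \cite{SY}. The large sieve treatment of the first moment goes back to \cite{Mu1}. Our last piece is bounded by Li's estimate and Cauchy--Schwarz, as is the end of the sum in \cite{HW}. Sieve majorants for representation numbers appear in \cite{Mat}.

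\subsection{Notations}
The normalized Hecke eigenvalues $\lambda(n)$ of $f$ are real and bounded by the divisor function $\tau(n)$. We write $\br z=1+|z|$ and $\tilde w(z)=\int w(u)e^{uz}\,du$. Implied constants may depend on the data in Theorem \ref{thm.main}, on fixed smooth functions and on $\varepsilon$. They do not depend on the parameters $J,K$ unless this is indicated. We always take $X$ large in terms of $J$ and $K$, and $o(1)$ refers to $X\to\infty$. The letter $I$ denotes a sufficiently large fixed number of derivatives.

\section{Preliminaries}

\subsection{The family and its weight}
Let $Q(\bx)=a_0x_1^2+a_1x_1x_2+a_2x_2^2$ be the homogenization of $Q$, let $\Delta$ be its discriminant, and put $\chi=\leg\Delta\cdot$. Write $t_0=u_0/v_0$ in lowest terms with $v_0>0$, and put $\bx_0=(u_0,v_0)$ and $d_0=Q(\bx_0)$. Let $\cP$ be a finite set of primes containing those below $100$, those dividing $qa_0\Delta d_0$, and those occurring in the definition of $\cV$. We replace $f$ by $f_{d_0}$ and keep the letter $q$ for its level. Thus $f$ has root number $-1$, and $q$ is composed of primes in $\cP$.

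\emph{Unless stated otherwise, $p$ denotes a prime outside $\cP$, and $l,m,n$ denote positive integers composed of such primes.} A superscript $\cP$ on an $L$-function removes the Euler factors at $\cP$.

Let $R$ be a large power of the product of the primes in $\cP$. Let $\Omega\ge0$ be a smooth function of integral $1$, supported in a small neighbourhood of $\bx_0$ in $\bR^2$. Put $X=B^2$ and $N=\log X$. If $\bx\equiv\bx_0\pmod R$ and $\Omega(\bx/B)\ne0$, then $t=x_1/x_2$ lies in $\cV$ and has height $O(B)$. Moreover
\[
m=m(\bx)=Q(\bx)/d_0
\]
is an integer in $[X/2,2X]$ that is congruent to $1$ modulo $8$ and modulo every prime in $\cP$. The twist to be studied is $f_m$. We define a measure on the integers $m$ by
\[
\mu(F)=\frac{R^2\zeta^{\cP}(2)}{X}\sum_{\substack{\bx\equiv\bx_0\ (R)\\ (x_1,x_2)=1}}\Omega(\bx/B)F(m(\bx)).
\]
Distinct $\bx$ give distinct $t$. It therefore suffices to show that the $m$ for which $L(s,f_m)$ has a simple central zero have measure $\gg1$.

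Fix a smooth $W\ge0$ with compact support in $(0,\infty)$ and $W=1$ on $[1/2,2]$. Put
\[
r(m)=\prod_{p\mid m}(1+\chi(p)).
\]

\begin{lemma}\label{lem.weight}
For $F\ge0$ we have $\mu(F)\ll X^{-1}\sum_mW(m/X)r(m)F(m)$.
\end{lemma}

\begin{proof}
The algebraic integer $2a_0x_1+a_1x_2+x_2\sqrt\Delta$ has norm $4a_0d_0m$. Since $\bx$ is primitive, it is not divisible by any $p\notin\cP$. Hence every $p\mid m$ splits, and there are $O(r(m))$ possibilities for the ideal that it generates. Both its conjugates have size $\asymp B$, so each ideal arises $O(1)$ times.
\end{proof}

\subsection{Approximate functional equation}
For an integer $d\ne0$ put
\[
L(s,d)=\sum_n\frac{\lambda(n)}{n^s}\leg dn,\qquad S_d(w)=\sum_n\frac{\lambda(n)}{\sqrt n}\leg dn w(\log n).
\]
Let $m=kh^2$ be in the support of $\mu$, with $k$ squarefree. Then $f_m=f_k$ has level $qk^2$ and root number $-1$. Define
\[
\gamma_m(s)=e^{s^2}\Big(\frac{k\sqrt q}{2\pi X}\Big)^s\frac{\Gamma(\kappa/2+s)}{\Gamma(\kappa/2)}\prod_{p\in\cP\text{ or }p\mid h}\frac{L_p(1/2+s,f_k)}{L_p(1/2,f_k)},
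\]
\[
V_m(x)=\frac1{2\pi i}\int_{(1)}\gamma_m(s)e^{xs}\frac{ds}{s^2},\qquad w_m(u)=\frac{V_m(N-u)}{N}.
\]
The function $X^s\gamma_m(s)L(1/2+s,m)$ is a nonzero multiple of $e^{s^2}$ times the completed $L$-function of $f_k$. It is odd, and a contour shift shows that its derivative at $0$ is $2NS_m(w_m)$. Therefore
\begin{equation}\label{eq.afe}
\operatorname*{ord}_{s=1/2}L(s,f_m)=1\iff S_m(w_m)\ne0 .
\end{equation}

Call $m$ \emph{regular} if $h\le Z:=\log N$. The sum of $r(k)$ over squarefree $k\le x$ is $O(x)$. So by Lemma \ref{lem.weight} the irregular $m$ have measure $\ll\sum_{h>Z}\tau(h)h^{-2}=o(1)$. For regular $m$ we have $\gamma_m(s)\ll Ze^{-|s|}$ in $-1/4\le\Re s\le1$. Hence $\gamma_m'(0)\ll Z$ and
\begin{equation}\label{eq.V}
V_m(x)=x+\gamma_m'(0)+O(Ze^{-x/4})\quad(x\ge0),\qquad V_m(x)=O(Ze^{x})\quad(x\le0).
\end{equation}
The same estimates hold for any fixed derivative of the $O$-terms.

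Fix a smooth real function $G$ supported in $[-1,1]$ with $\int G^2=1$, and put
\[
A_d(\alpha,\theta)=\sum_n\frac{\lambda(n)}{n^{1/2+i\theta}}\leg dn G(\log n-\alpha).
\]
Fourier inversion gives
\begin{equation}\label{eq.window}
S_d(w)=\iint c(\alpha,\theta)A_d(\alpha,\theta)\,d\alpha\,d\theta,\qquad c(\alpha,\theta)=\frac1{2\pi}\int w(u)G(u-\alpha)e^{i\theta u}\,du .
\end{equation}

\subsection{Some random Euler products}\label{subsec.random}
We use the following standard facts. The function $L(s,\sym^2f)$ is entire and polynomially bounded in vertical strips. The reciprocals of $\zeta(s)$ and $L(s,\sym^2f)$, and any fixed derivatives of them, are holomorphic and polynomially bounded on $\Re s\ge1$. The prime number theorem holds for both functions with error $O(x/\log^3x)$. (For the last two facts see, for example, \cite[Theorems 1.1 and 2.1]{HT}.) Thus, for $1\le y\le y'$ and $|\tau|\le2$,
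\begin{equation}\label{eq.primes}
\sum_{e^y<p\le e^{y'}}\frac1{p^{1+i\tau}}=\int_y^{y'}e^{-i\tau u}\frac{du}u+O\Big(\frac1y\Big),\qquad \sum_{e^y<p\le e^{y'}}\frac{\lambda(p^2)}{p^{1+i\tau}}\ll\frac1y .
\end{equation}
Also $\lambda(p)^2=1+\lambda(p^2)$, and $\sum_p\chi(p)/p$ converges.

A \emph{model} is a sequence of independent random variables $\bX(p)\in\{0,\pm1\}$ with $|\bE\bX(p)|\le C_0p^{-1/2}$. We extend $\bX$ completely multiplicatively, and write $\delta_p$ for the probability that $\bX(p)=0$. The model is \emph{balanced} if $\bE\bX(p)=0$ for all $p$ and $\sum_p\delta_p/p\le C_0$. The estimates below depend on the model only through $C_0$. We write $\bE_0$ and $\bE_1$ for the balanced models with
\[
\delta_p=\frac1p\qquad\text{and}\qquad\delta_p=\frac{1+\chi(p)}{p+1}
\]
respectively.

We regard a Dirichlet polynomial $P=\sum c_n\bX(n)$ also as a function of $m$, by substituting $\leg mn$ for $\bX(n)$. In the same way $S(w)$ and $A(\alpha,\theta)$ are random variables. We put $[P]=\sum|c_n|n^4$, so that $[P_1P_2]\le[P_1][P_2]$.

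For $1\le y\le y'$ define
\[
L_p(s)=\Big(1-\frac{\lambda(p)\bX(p)}{p^{1/2+s}}+\frac{\bX(p)^2}{p^{1+2s}}\Big)^{-1},\qquad F_{y,y'}(s)=\prod_{e^y<p\le e^{y'}}L_p(s).
\]
We abbreviate $F_y(s)=F_{1,y}(s)$, which is the product over all $p\le e^y$, and we omit the argument when $s=0$. For fixed real $b$ we have $L_p(0)^b=1+O(p^{-1/2})$. So multiplying the probability measure by $F_{y,y'}^b$ and renormalizing gives another model, with $C_0$ increased in terms of $b$ only. We call this \emph{tilting}.

\begin{lemma}\label{lem.euler}
In a balanced model, for fixed real $b$ and $|\tau|,|\tau'|\le1$,
\[
\bE F_{y,y'}^b\asymp\Big(\frac{y'}y\Big)^{b(b-1)/2},\qquad \bE\big(F_{y,y'}(i\tau)F_{y,y'}(-i\tau')\big)\ll\min\Big(\frac{y'}y,\ 1+\frac1{y|\tau-\tau'|}\Big),
\]
and $\bE_1F_{y,y'}(i\tau)=1+O(1/y)$. For all real $\tau$ we have $\bE|F_{y,y'}(i\tau)|^2\ll(y'/y)^{10}$.
\end{lemma}

\begin{proof}
Let $s,s'$ be purely imaginary. Up to errors $O(\delta_p/p+p^{-3/2})$, the means of $L_p(0)^b$, $L_p(s)$ and $L_p(s)L_p(s')$ are
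\[
1+\frac{b^2\lambda(p)^2+b(\lambda(p)^2-2)}{2p},\qquad 1+\frac{\lambda(p^2)}{p^{1+2s}},\qquad 1+\frac{\lambda(p)^2}{p^{1+s+s'}}+\frac{\lambda(p^2)}{p^{1+2s}}+\frac{\lambda(p^2)}{p^{1+2s'}}.
\]
Multiply over $p$ and use \eqref{eq.primes}. The last assertion needs only $|\lambda(n)|\le\tau(n)$.
\end{proof}

Fix a smooth $\phi:\bR\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $|b|\le1$ and $D\ge y'$. The \emph{truncation of $F_{y,y'}^b$ at $D$} is the polynomial $T$ obtained by multiplying the $n$-th term of its Dirichlet series by $\phi((\log n)/D)$. Its coefficients are real and at most $\tau(n)n^{-1/2}$ in size, so $[T]\ll e^{5D}$.

\begin{lemma}\label{lem.trunc}
In any model, for fixed $a\ge1$, there is a constant $C$ such that for all real $\tau$
\[
\big\|(F_{y,y'}(i\tau)/F_{y,y'})^b-1\big\|_{L^a}\ll|\tau|y'\br{\tau y'}^C,\qquad \big\|TF_{y,y'}^{-b}-1\big\|_{L^a}\ll y'/D .
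\]
\end{lemma}

\begin{proof}
Let $\Re s\ge-1/y'$ and $p\le e^{y'}$. Then $|p^{-s}|\le e$ and $\epsilon_p:=|p^{-s}-1|\ll\min(1,|s|\log p)$. Since $p>100$,
\[
\log\big(L_p(s)/L_p(0)\big)=\lambda(p)\bX(p)p^{-1/2}(p^{-s}-1)+O(\epsilon_p/p).
\]
Hence $\bE|L_p(s)/L_p(0)|^{ab}=1+O(\epsilon_p/p)$, and so $\|(F_{y,y'}(s)/F_{y,y'})^b\|_{L^a}\ll\br{sy'}^C$. This gives the first bound for $|\tau|\ge1/(2y')$. For smaller $\tau$ use Cauchy's formula on the circle $|s|=1/y'$. The second bound follows from $T=\frac1{2\pi}\int F_{y,y'}(i\tau/D)^b\,\tilde\phi(i\tau)\,d\tau$ and $\phi(0)=1$.
\end{proof}

Suppose that $T^{(1)},\dots,T^{(\ell)}$ are truncations of a bounded number of such powers $F^{(1)},\dots,F^{(\ell)}$. Tilt by $(F^{(1)}\cdots F^{(\ell)})^2$, and apply H\"older's inequality and Lemma \ref{lem.trunc} in the tilted model. This gives
\begin{equation}\label{eq.product}
\bE\big(T^{(1)}\cdots T^{(\ell)}\big)^2\ll\bE\big(F^{(1)}\cdots F^{(\ell)}\big)^2 .
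\end{equation}

\begin{lemma}\label{lem.piece}
Let $N^{1/100}\le y\le D\le H\le N$, and let $T$ be the truncation of $F_y^{-1/100}$ at $D$. Let $w$ be supported in an interval of length $4H$ contained in $(-\infty,N]$, with $w^{(\ell)}\ll H^{-\ell}$ for $0\le\ell\le I$. In a balanced model,
\[
\bE|S(w)T^{100}|^2\ll\frac Hy\log\frac{2N}H .
\]
\end{lemma}

\begin{proof}
We have $S(w)=\frac1{2\pi}\int F_y(i\tau)F_{y,N}(i\tau)\tilde w(i\tau)\,d\tau$ and $\tilde w(i\tau)\ll H\br{H\tau}^{-I}$. Lemma \ref{lem.trunc} and H\"older's inequality give $\|F_y(i\tau)T^{100}\|_{L^2}\ll\br{H\tau}^C$. By independence, the mean square is
\[
\ll H^2\iint\br{H\tau}^{C-I}\br{H\tau'}^{C-I}\big|\bE\big(F_{y,N}(i\tau)F_{y,N}(-i\tau')\big)\big|\,d\tau\,d\tau' .
\]
Now apply Lemma \ref{lem.euler}. The range $\max(|\tau|,|\tau'|)>1$ contributes $O(N^{10}H^{C+1-I})=O(1)$, and the remaining range gives the stated bound.
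\end{proof}

\subsection{Roadmap to the proof of Theorem \ref{thm.main}}
Let $K>J$ be large integers. Put $H_j=2^{-j}N$, and let $j_*$ be the least $j$ with $H_j\le N^{1/50}$. For $J\le j<j_*$ put
\[
D_j=2^{-j/200}H_j,\qquad y_j=2^{-j/100}H_j\ge N^{1/100}.
\]
Let $T_j$ and $T_j^+$ be the truncations of $F_{y_j}^{-1/100}$ and $F_{y_j}^{1/100}$ at $D_j$. For the last index put $y_{j_*}=1$ and $T_{j_*}=T_{j_*}^+=1$. The mollifiers are $M_j=T_j^{100}$, and we write $M=M_K$. The amplifier $U$ is the truncation of $F_{y_K,y_J}$ at $D_J$. Put
\[
\cU=\bE_1F_{y_K,y_J}^2\asymp y_J/y_K,\qquad \mu'(F)=\mu(U^2F)/\cU .
\]
Finally, fix a smooth $\Phi$ with $\Phi(x)=0$ for $x\le1/2$ and $\Phi(x)=1$ for $x\ge1$, and put
\[
\Phi_j(u)=\Phi\Big(\frac{N-u}{H_j}\Big),\qquad w^\circ(u)=\Big(1-\frac uN\Big)\big(\Phi_{J-1}(u)-\Phi_{-1}(u)\big).
\]
Then $w^\circ(0)=1$, and $w^\circ(u)=0$ for $u\ge N-H_J$. The theorem rests on two propositions.

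\begin{prop}\label{prop.first}
We have $\mu\big(S_m(w^\circ)MU\big)=\cU\big(1+O(2^{-J/200})+o(1)\big)$ and $\mu(U^4)\ll_K1$.
\end{prop}

\begin{prop}\label{prop.tail}
For every set $\cC$,
\begin{equation}\label{eq.head}
\mu\big(|S_m(w^\circ)MU|\mathbf 1_{\cC}\big)\ll_J\cU\,\mu'(\cC)^{1/8}.
\end{equation}
There is a set $\cB$ with $\mu'(\cB)\ll2^{-K/200}+o(1)$ such that
\begin{equation}\label{eq.tail}
\mu\big(|S_m(w_m-w^\circ)MU|\mathbf 1_{m\notin\cB}\big)\ll\cU\big(2^{-J/3}+2^{J-K/3}+o(1)\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\cZ$ be the set of $m$ with $S_m(w_m)\ne0$. Outside $\cZ$ we have $|S_m(w^\circ)|=|S_m(w_m-w^\circ)|$. The two propositions, with $\cC=\cZ\cup\cB$, give
\[
1\le C\big(2^{-J/200}+2^{J-K/3}\big)+C_J\big(\mu'(\cZ)+C2^{-K/200}\big)^{1/8}+o(1),
\]
where $C$ is independent of $J$ and $K$, and $C_J$ is independent of $K$. Fix $J$ large, and then fix $K$ large in terms of $J$. It follows that $\mu'(\cZ)\gg1$ for all large $X$. By Cauchy--Schwarz, $\mu'(\cZ)^2\ll\mu(U^4)\mu(\cZ)$. Hence $\mu(\cZ)\gg1$, and \eqref{eq.afe} completes the proof.
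\end{proof}

The proof of Proposition \ref{prop.tail} uses the following mean square estimates over all integers $m$. Put $c_W=\int W\cdot\prod_{p\in\cP}(1-1/p)$.

\begin{prop}\label{prop.second}
There is a constant $C$ such that, for all $V\ge1$ and all real $\alpha,\theta$,
\begin{equation}\label{eq.Li}
\sum_{m\le V}|A_m(\alpha,\theta)|^2\ll V\br\theta^C .
\end{equation}
Let $2\le H\le N$, and let $w$ vanish on $[N-H,\infty)$ and satisfy $w^{(\ell)}\ll1$ for $0\le\ell\le I$. Then, for every Dirichlet polynomial $P$,
\begin{equation}\label{eq.twisted}
\frac1X\sum_mW\Big(\frac mX\Big)|S_m(w)|^2P(m)=c_W\bE_0\big(|S(w)|^2P\big)+O\big([P]N^2e^{-H/2}\big).
\end{equation}
\end{prop}

We prove Propositions \ref{prop.first}, \ref{prop.second} and \ref{prop.tail} in \S\ref{sec.first}, \S\ref{sec.second} and \S\ref{sec.tail} respectively.

\section{Proof of Proposition \ref{prop.first}}\label{sec.first}

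\subsection{The error term}
We use Heath-Brown's quadratic large sieve \cite[Theorem 1]{HB} in the following form, which follows on extracting the square part of $d$. If $|c_d|\le1$ and $n_0$ runs over odd squarefree integers, then
\begin{equation}\label{eq.HB}
\sum_{n_0\le Y_0}\Big|\sum_{0<|d|\le Y_1}c_d\leg d{n_0}\Big|\ll(Y_0Y_1)^{1/2+\varepsilon}(Y_0+Y_1)^{1/2}.
\end{equation}

\begin{lemma}\label{lem.typeI}
For $1\le Y\le X$,
\[
\sum_{n\le Y}\Big|\mu\Big(\leg mn\Big)-\bE_1\bX(n)\Big|\ll YX^{-1/2+\varepsilon}.
\]
In particular, $\mu(P)=\bE_1P+O([P]X^{-1/3})$ for every Dirichlet polynomial $P$ of length at most $X$.
\end{lemma}

\begin{proof}
The symbol $\leg{Q(\bx)}p$ is constant on the nonzero points of each line through the origin in $\mathbb F_p^2$. It vanishes on $1+\chi(p)$ lines, and takes each sign on half of the others. Summing line by line, we find that the normalized Fourier coefficient of $\leg{Q(\bx)}p$ at $\bh$ is $p^{-1}\leg{Q(h_2,-h_1)}p$. The coefficient of $\leg{Q(\bx)}p^2$ at $\bh\not\equiv0$ has size at most $1/p$. Both coefficients are unchanged when $\bh$ is multiplied by a unit.

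Let $\bar\delta(n)$ be the mean of $\leg{Q(\bx)}n$ over $\bx$ modulo $n$. For a class $\mathbf c$ modulo $R$ and $0<B'\le B$, put
\[
E(n)=\sum_{\bx\equiv\mathbf c\ (R)}\Omega(\bx/B')\leg{Q(\bx)}n-\frac{B'^2}{R^2}\bar\delta(n).
\]
For $B'<1$ we have $E(n)\ll B'^2$, since $\Omega$ vanishes near the origin. For $B'\ge1$ we claim that
\begin{equation}\label{eq.claim}
\sum_{n\le Y}|E(n)|\ll X^\varepsilon YB' .
\end{equation}
The lemma follows by M\"obius inversion over the common divisor $l$ of $x_1,x_2$, with $B'=B/l$. Only $l$ prime to $n$ contribute. The main terms add up to $\leg{d_0}n\bar\delta(n)\prod_{p\mid n}(1-p^{-2})^{-1}=\bE_1\bX(n)$.

To prove \eqref{eq.claim}, write $n=n_0n_1^2$ with $n_0$ squarefree. Let $g$ be the product of the primes dividing $n_1$ but not $n_0$. Fix $n_1$, $g$, the class of $n_0$ modulo $R$, and a dyadic range $n_0\asymp Y_0\le Y/n_1^2$. It suffices to bound the sum over $n_0$ by $X^\varepsilon Y_0gB'$. Note that $Q$ does not vanish on $\bZ^2\setminus\{0\}$, and that it takes each value $O(X^\varepsilon)$ times on vectors of length $X^{O(1)}$.

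If $Y_0g^2>B'^2$, then \eqref{eq.HB} bounds the lattice sums by $X^\varepsilon Y_0^{1/2}B'(Y_0+B'^2)^{1/2}\ll X^\varepsilon Y_0gB'$. The term $\bar\delta(n)$ occurs only for $n_0=1$, and it contributes $\ll B'^2\ll Y_0gB'$.

If $Y_0g^2\le B'^2$, Poisson summation modulo $Rn_0g$ gives
\[
E(n)=\frac{B'^2}{R^2n_0}\sum_{\bh\ne0}c(\bh)\leg{Q(h_2,-h_1)}{n_0}\widehat\Omega\Big(\frac{B'\bh}{Rn_0g}\Big),
\]
where $c(\bh)$ is independent of $n_0$ and $|c(\bh)|\le(g,h_1,h_2)/g$. We truncate at $|\bh|\le X^\varepsilon Y_0g/B'$, and separate $n_0$ from $\widehat\Omega$ by partial summation. Then we fix $g_1=(g,h_1,h_2)$ and divide $\bh$ by $g_1$. Now \eqref{eq.HB} applies with $Y_1\ll X^{2\varepsilon}(Y_0g/(B'g_1))^2\le X^{2\varepsilon}Y_0$. Up to a factor $X^{O(\varepsilon)}$, it gives
\[
\frac{B'^2}{Y_0}\cdot\frac{g_1}g\cdot Y_0\cdot\frac{Y_0g}{B'g_1}=Y_0B' .\qedhere
\]
\end{proof}

For large $J$, the polynomial $S(w^\circ)MU$ has length at most $\exp(N-H_J+101D_J)\le X^{1-2^{-J-1}}$. Its coefficients are $O(n^{-1/2+\varepsilon})$. Lemma \ref{lem.typeI}, applied on dyadic ranges, gives
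\[
\mu\big(S_m(w^\circ)MU\big)=\bE_1\big(S(w^\circ)MU\big)+o(1).
\]
It also gives $\mu(U^4)=\bE_1U^4+o(1)$, which is $O_K(1)$ by \eqref{eq.product} and Lemma \ref{lem.euler}.

\subsection{The main term}
By independence,
\[
\bE_1\big(S(w^\circ)MU\big)=\frac1{2\pi}\int\tilde w^\circ(i\tau)\,\bE_1\big(F_{y_J}(i\tau)MU\big)\,\bE_1F_{y_J,N}(i\tau)\,d\tau .
\]
Splitting $w^\circ$ by means of the functions $\Phi_j-\Phi_{j-1}$ shows that $\tilde w^\circ(i\tau)\ll\sum_{0\le j<J}2^{-j}H_j\br{H_j\tau}^{-I}$. We write
\[
F_{y_J}(i\tau)MU=F_{y_K,y_J}^2\cdot\frac{F_{y_J}(i\tau)}{F_{y_J}}\cdot\big(T_KF_{y_K}^{1/100}\big)^{100}\cdot\frac U{F_{y_K,y_J}} .
\]
Tilt by the first factor, and apply Lemma \ref{lem.trunc} and H\"older's inequality to the other three. This gives
\[
\bE_1\big(F_{y_J}(i\tau)MU\big)=\cU\Big(1+O\big((|\tau|y_J+2^{-J/200})\br{\tau y_J}^C\big)\Big).
\]
By Lemma \ref{lem.euler}, $\bE_1F_{y_J,N}(i\tau)=1+o(1)$ for $|\tau|\le1$, and the range $|\tau|>1$ contributes $o(1)$. Finally, $y_J/H_j\le2^{-J/100}$ for $j<J$, and $\frac1{2\pi}\int\tilde w^\circ(i\tau)\,d\tau=w^\circ(0)=1$. This proves Proposition \ref{prop.first}.

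\section{Proof of Proposition \ref{prop.second}}\label{sec.second}

In this section $k$ runs over all squarefree integers, of either sign and possibly divisible by primes in $\cP$. Let $\cD$ be the finite set of those $k$ that are composed of primes in $\cP$. Let $C_1$ be a large constant depending only on $f$ and $\cP$, and put $C_2=10C_1$. For an auxiliary parameter $V_0\ge1$ define
\[
\rho(V)=V\Big(1+\frac V{V_0}\Big)^2,\qquad \cM(V;\alpha,\theta)^2=\sum_{|k|\le V}|A_k(\alpha,\theta)|^2,\qquad \cL=\sup_{V\ge1,\ \alpha,\theta\in\bR}\frac{\cM(V;\alpha,\theta)}{\rho(V)^{1/2}\br\theta^{C_2}} .
\]
For $V'\ge V$ we have $V'/V\le\rho(V')/\rho(V)\le(V'/V)^3$. Since $L(s,k)=L^{\cP}(s,f_k)$ is entire,
\begin{equation}\label{eq.AL}
A_k(\alpha,\theta)=\frac1{2\pi}\int L(\tfrac12+i\tau,k)\,\tilde G(i\tau-i\theta)e^{i\alpha(\tau-\theta)}\,d\tau .
\end{equation}
The convexity bound gives $L(\frac12+i\tau,k)\ll|k|\br\tau$, so $\cL$ is finite. We shall show that $\cL\ll1$. All implied constants are independent of $V_0$.

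By \eqref{eq.AL} and Fourier inversion, every Schwartz function $\varphi$ satisfies
\begin{equation}\label{eq.LA}
\begin{split}
\int L(\tfrac12+i\tau,k)\varphi(\tau)\,d\tau&=\iint c_\varphi(\alpha,\theta)A_k(\alpha,\theta)\,d\alpha\,d\theta,\\
c_\varphi(\alpha,\theta)&=\frac1{2\pi}\int\varphi(\tau)\tilde G(i\theta-i\tau)e^{i\alpha(\theta-\tau)}\,d\tau .
\end{split}
\end{equation}
Apply this in two variables, integrate by parts twice in each, and use Cauchy--Schwarz in $k$. Uniformly in real $\beta_1,\beta_2$, we obtain
\begin{equation}\label{eq.bilinear}
\sum_{|k|\le V}\Big|\iint\varphi(\tau_1,\tau_2)\prod_{j=1}^2L(\tfrac12+i\tau_j,k)e^{i\beta_j\tau_j}\,d\tau_j\Big|\ll\cL^2\rho(V)\sum_{\ell_1,\ell_2\le2}\iint|\partial_1^{\ell_1}\partial_2^{\ell_2}\varphi|\prod_{j=1}^2\br{\tau_j}^{C_2}d\tau_j .
\end{equation}

\subsection{The off-diagonal terms}

\begin{lemma}\label{lem.poisson}
Let $c\in\cD$, $Y\ge V\ge1$ and $\alpha_1,\alpha_2\le\log V$. Then
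\begin{multline*}
\sum_mW\Big(\frac mY\Big)\leg{cm}l\prod_{j=1}^2A_{cm}(\alpha_j,\theta_j)=c_WY\,\bE_0\Big(\bX(l)\prod_{j=1}^2A(\alpha_j,\theta_j)\Big)\\
+O\Big(l^4\cL^2\rho(V)(Y/V)^{1/8}\big(\br{\theta_1}\br{\theta_2}\big)^{C_2+C_1}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $n_0$ be the squarefree part of $n$, and put $\psi=\leg\cdot{n_0}$. Then
\[
\sum_m\leg mn m^{-s}=L^{\cP}(s,\psi)\prod_{p\mid n}\big(1-\psi(p)p^{-s}\big).
\]
The functional equation has the form $L^{\cP}(s,\psi)=\gamma(s,n)n_0^{1/2-s}L^{\cP}(1-s,\psi)$, where $\gamma(s,n)$ depends on $n$ only through the signs $\leg{c'}n$ with $c'\in\cD$. Hence $\leg cn\gamma(s,n)$ is a linear combination of these signs. The coefficients are holomorphic and polynomially bounded in $-3\le\Re s\le1/8$.

We apply Mellin inversion to $W$, move to $\Re s=-3$, and expand the Euler product using
\[
\big(1-\psi(p)p^{s-1}\big)^{-1}=\frac{1+\psi(p)p^{s-1}}{1-p^{2s-2}}\qquad(p\nmid n_0).
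\]
The result is
\begin{equation}\label{eq.dual}
\sum_mW\Big(\frac mY\Big)\leg{cm}n=c_WY\,\bE_0\bX(n)+\sum_k\int_{(-3)}\eta_k(s)Y^s|k|^{s-1}n^{1/2-s}g_{k,s}(n)\,ds .
\end{equation}
Here $\eta_k$ includes $\zeta^{\cP}(2-2s)$ and the Mellin transform of $W$. It is independent of $n$, and belongs to a finite set of functions that are holomorphic and rapidly decreasing in $-3\le\Re s\le1/8$. The function $g=g_{k,s}$ is multiplicative. With $\beta=p^{2s-1}$ and $\ell\ge1$, it is given by
\[
g(p^{2\ell-1})=\leg kp\beta^{\ell-1}(1-p^{2s-2}),\qquad g(p^{2\ell})=\begin{cases}\beta^\ell(1-1/p)&\text{if }p\nmid k,\\ \beta^{\ell-1}(\beta-1)&\text{if }p\mid k.\end{cases}
\]
So for $\Re s\le1/8$,
\begin{equation}\label{eq.g}
|g(p^\ell)|\le2,\qquad g(p)=\leg kp+O(p^{-7/4}),\qquad g(p^2)=\leg kp^2-1+O(p^{-3/4}).
\end{equation}
In \eqref{eq.dual} we move the terms with $|k|\le V$ to $\Re s=1/8$.

Now take $n=ln_1n_2$. Put
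\[
\Psi(s_1,s_2)=\zeta^{\cP}(s_1+s_2)L^{\cP}(s_1+s_2,\sym^2f)L^{\cP}(2s_1,\sym^2f)L^{\cP}(2s_2,\sym^2f),
\]
and define an Euler product $E=E_{k,s,l}$ by
\begin{equation}\label{eq.factor}
\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)g(ln_1n_2)}{n_1^{s_1}n_2^{s_2}}=\frac{L(s_1,k)L(s_2,k)}{\Psi(s_1,s_2)}E(s_1,s_2).
\end{equation}
Its local factor is a power series in $z_j=p^{-s_j}$ whose coefficients of degree $\ell$ are $\ll(\ell+1)^{O(1)}$. The local factor of $\Psi$ begins with $1+\lambda(p^2)(z_1^2+z_2^2)+\lambda(p)^2z_1z_2$. So for $p\nmid l$, \eqref{eq.g} shows that the local factor of $E$ has constant term $1$, linear coefficients $O(p^{-7/4})$ and quadratic coefficients $O(p^{-3/4})$. Hence the Dirichlet coefficients of $E$ are bounded by numbers $e^*(l_1,l_2)$, independent of $k$ and $s$, with
\[
\sum_{l_1,l_2}e^*(l_1,l_2)(l_1l_2)^{-1/2}\ll l^{1/2}.
\]

For fixed $k$ and $s$, the sum over $n_1,n_2$ that arises from \eqref{eq.dual} is $l^{1/2-s}$ times the integral of \eqref{eq.factor} against
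\[
\prod_{j=1}^2\tilde G(s_j-s-i\theta_j)e^{\alpha_j(s_j-s-i\theta_j)}\frac{ds_j}{2\pi i}.
\]
We move to $\Re s_j=1/2$, where $1/\Psi$ and its first four derivatives are polynomially bounded. We then expand $E$ and apply \eqref{eq.bilinear} for each pair $l_1,l_2$. With $\sigma=\Re s$, the sum over $|k|\le V'$ of the absolute values is
\[
\ll l^4V^{1-2\sigma}\cL^2\rho(V')\big(\br s^2\br{\theta_1}\br{\theta_2}\big)^{C_2+C_1}.
\]
It remains to sum $Y^\sigma V^{1-2\sigma}V'^{\,\sigma-1}\rho(V')$ over dyadic $V'$. The range $V'\le V$, where $\sigma=1/8$, gives $O((Y/V)^{1/8}\rho(V))$. The range $V'>V$, where $\sigma=-3$, gives $O((V/Y)^3\rho(V))$.
\end{proof}

\subsection{The diagonal terms}
We have
\begin{equation}\label{eq.diag}
\bE_0|A(\alpha,\theta)|^2\ll\br\theta^{C_1}.
\end{equation}
Indeed, we may assume $\alpha\ge-1$. The series $\sum\lambda(n_1)\lambda(n_2)\bE_0\bX(n_1n_2)n_1^{-s_1}n_2^{-s_2}$ is $\Psi(s_1,s_2)$ times an Euler product that converges absolutely for $\Re s_j>1/4$. The left side of \eqref{eq.diag} is the integral of this series at $(\frac12+i\theta+z_1,\frac12-i\theta+z_2)$ against $\tilde G(z_1)\tilde G(z_2)e^{\alpha(z_1+z_2)}$. Move to $\Re z_1=1/20$ and $\Re z_2=-1/10$. The only pole is at $z_2=-z_1$, and its residue does not depend on $\alpha$. Both resulting integrals are $O(\br\theta^{C_1})$.

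\subsection{The bound for $\cL$}
Suppose first that $\alpha\le\log V$. Let $P$ be a large number and put $Y=2P^2V$. Removing the Euler factor at $p$ shows that
\[
|A_k(\alpha,\theta)|^2\ll|A_{kp^2}(\alpha,\theta)|^2+\frac1p\sum_{\ell=1}^2|A_k(\alpha-\ell\log p,\theta)|^2 .
\]
For $|k|\le V$ write $k=ck'$ with $c\in\cD$ and $k'>0$ prime to $\cP$. We sum the inequality, with weight $(\log p)/p$, over the primes with $Y/2\le k'p^2\le Y$. These primes are at least $P$, and their total weight is $\gg1$. Now sum over $k$. The integers $kp^2$ are distinct, so Lemma \ref{lem.poisson} and \eqref{eq.diag} give
\[
\cM(V;\alpha,\theta)^2\ll\frac{\log P}P\Big(P^2V\br\theta^{C_1}+P^{1/4}\cL^2\rho(V)\br\theta^{2C_2+2C_1}\Big)+\frac1P\cL^2\rho(V)\br\theta^{2C_2}.
\]
For general $\alpha$ we can apply this with $\max(V,e^\alpha)$ in place of $V$. Thus, for all $\alpha$,
\begin{equation}\label{eq.short}
\cM(V;\alpha,\theta)\ll\max(1,e^\alpha/V)^{3/2}\rho(V)^{1/2}\big(P\br\theta^{C_1}+P^{-1/4}\cL\br\theta^{C_2+C_1}\big).
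\end{equation}

Now suppose that $\alpha>\log V$. The functional equation of $f_k$ reads
\[
L(\tfrac12-z,k)=|k|^{2z}\Gamma_k(z)L(\tfrac12+z,k),
\]
where $\Gamma_k$ belongs to a finite set of functions that are holomorphic and polynomially bounded in $-1/4\le\Re z\le3$. So by \eqref{eq.AL}, $A_k(\alpha,\theta)$ has the form \eqref{eq.LA} with
\[
\varphi(\tau)=\frac{e^{-i\alpha\theta}}{2\pi}\Gamma_k(i\tau)\tilde G(-i\tau-i\theta)e^{i(2\log|k|-\alpha)\tau}.
\]
Consider a range $V'/2<|k|\le V'$ with $1\le V'\le V$, and put $\beta=2\log V'-\alpha\le\log V'$. Integrating by parts, or moving to $\Re(i\tau)=2$, we find that
\[
c_\varphi(\alpha',\theta')\ll\br\theta^{C_1}\br{\theta+\theta'}^{-C_2-C_1-2}\min\big(\br{\alpha'-\beta}^{-2},e^{-2(\alpha'-\beta)}\big).
\]
We apply Minkowski's inequality and \eqref{eq.short} on each such range, and sum over dyadic $V'$. Together with the first case, this shows that for all $V,\alpha,\theta$,
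\[
\cM(V;\alpha,\theta)\ll\rho(V)^{1/2}\big(P\br\theta^{2C_1}+P^{-1/4}\cL\br\theta^{C_2+2C_1}\big).
\]
Take $P=P_0\br\theta^{8C_1}$. Then $\cL\ll P_0+P_0^{-1/4}\cL$, and a large fixed $P_0$ gives $\cL\ll1$. Letting $V_0\to\infty$, we may replace $\cL^2\rho(V)$ by $V$ in all the estimates above.

\subsection{Completion of the proof}
We have $|A_{kh^2}(\alpha,\theta)|\le\sum_{l\mid h^2}\tau(l)|A_k(\alpha-\log l,\theta)|$. Since $\sum_h\tau(h^2)^4h^{-2}$ converges, \eqref{eq.Li} follows.

For \eqref{eq.twisted} we may cut $w$ off smoothly so that it vanishes for $u\le-1$. In \eqref{eq.window} we then have $c(\alpha,\theta)\ll\br\theta^{-I}$, with support in $-2\le\alpha\le N-H+1$. Now apply Lemma \ref{lem.poisson} with $c=1$, $Y=X$ and $V=Xe^{1-H}$ to each term of the polynomial $P$. This proves Proposition \ref{prop.second}.

\section{Proof of Proposition \ref{prop.tail}}\label{sec.tail}

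\subsection{The prime factors of $m$}
We first check that the amplifier does not distort the factorization of $m$.

\begin{lemma}\label{lem.anatomy}
For any numbers $z_p\in[1,4]$,
\[
\mu'\Big(\prod_{p\mid m}z_p\Big)\ll\exp\Big(\sum_{p\le2X}\frac{(z_p-1)(1+\chi(p))}p\Big).
\]
\end{lemma}

\begin{proof}
For squarefree $l$ put $z'(l)=\prod_{p\mid l}(z_p-1)$, so that $\prod_{p\mid m}z_p=\sum_{l\mid m}z'(l)$. If $l\mid m$ is chosen with probability proportional to $z'(l)$, then each $p\mid m$ divides $l$ with probability at most $3/4$. By Markov's inequality, $l\le m^{4/5}$ with probability at least $1/16$. Hence
\[
\prod_{p\mid m}z_p\le16\sum_{l\mid m,\ l\le(2X)^{4/5}}z'(l).
\]
It suffices to show that $\mu(U^2\mathbf 1_{l\mid m})\ll\cU\,r(l)/l$ for these $l$.

The primitive $\bx$ with $l\mid Q(\bx)$ are covered by $r(l)$ lattices $\Lambda$ of index $l$, on each of which $l\mid Q$. Since $Q$ does not vanish on $\bZ^2\setminus\{0\}$, the nonzero vectors of $\Lambda$ have length $\gg\sqrt l$. So $\Lambda$ has a fundamental parallelogram of diameter $\ll\sqrt l$. For $n\le e^{2D_J}$, comparison with an integral on each coset of $Rn\Lambda$ gives
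\[
\sum_{\substack{\bx\in\Lambda\\ \bx\equiv\bx_0\ (R)}}\Omega(\bx/B)\leg{m(\bx)}n=\frac X{R^2l}\big(\bE_\Lambda\bX(n)+O(nX^{-1/10})\big).
\]
Here $\bE_\Lambda$ is a model with $\bE_\Lambda\bX(p)=0$, in which $\delta_p=1$ for $p\mid l$ and $\delta_p\le2/p$ otherwise. Only the primes $p>e^{y_K}$ occur in $U$, and $l$ has $O(N)$ prime factors. So the model is balanced on these primes, and $\bE_\Lambda U^2\ll\cU$ by \eqref{eq.product} and Lemma \ref{lem.euler}. Also $[U]^2\ll X^{1/20}$ for large $J$. We drop the primitivity condition by positivity, and the claim follows.
\end{proof}

Let $\omega(y,y')$ be the number of primes $p\mid m$ with $e^y<p\le e^{y'}$, and put $\omega(y)=\omega(y,N+1)$. For $J\le j<j_*$ let $\cE_j$ be the set of $m$ for which the product of the primes $p\mid m$ with $p\le e^{y_j}$ is at most $e^{D_j/2}$. Let $\cE_{j_*}$ be the set of all $m$. Lemma \ref{lem.anatomy} gives
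\begin{equation}\label{eq.anatomy}
\mu'\big(z^{\omega(y,y')}\big)\ll(y'/y)^{z-1}\quad(1\le z\le4),\qquad \mu'(m\notin\cE_j)\ll\exp\big(-\tfrac122^{j/200}\big).
\end{equation}
For the second bound we take $z_p=p^{1/y_j}$ when $p\le e^{y_j}$, and $z_p=1$ otherwise.

For $J\le j\le j_*$ define
\[
\Theta_j(m)=2^{j'-j}\,2^{\omega(y_{j'})},\qquad\text{where $j'\ge j$ is the least index with }m\in\cE_{j'}.
\]
If $j'>j$, then $m\notin\cE_{j'-1}$. Also $N/y_{j'}\le4^{j'}$ for all $j'$. So \eqref{eq.anatomy} and H\"older's inequality, summed over $j'$, give
\begin{equation}\label{eq.Theta}
\mu'(\Theta_j)\ll N/y_j,\qquad \mu'(\Theta_J\mathbf 1_{\cC})\ll_J\mu'(\cC)^{1/4}.
\end{equation}
For $j<J$ we put $\Theta_j=\Theta_J$.

\subsection{The mean square of each piece}
For $u\ge0$ we have $1=\sum_{0\le j<j_*}(\Phi_j-\Phi_{j-1})+(1-\Phi_{j_*-1})$. For $0\le j<j_*$ put
\[
\cS_j(m)=2^{-j}\sup_w|S_m(w)|,
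\]
where $w$ runs over smooth functions supported in $H_j/2\le N-u\le2H_j$ with $|w^{(\ell)}|\le H_j^{-\ell}$ for $0\le\ell\le I+2$. For regular $m$ in the support of $\mu$ put $\cS_{j_*}(m)=|S_m(w_m(1-\Phi_{j_*-1}))|$, and put $\cS_{j_*}(m)=0$ otherwise. We have $S_m(w^\circ)\ll\sum_{j<J}\cS_j$. For regular $m$, \eqref{eq.V} gives
\begin{equation}\label{eq.decomp}
S_m(w_m-w^\circ)\ll\frac{2^JZ}N\sum_{j<J}\cS_j+\sum_{J\le j\le j_*}\cS_j .
\end{equation}

\begin{lemma}\label{lem.meansquare}
For $j\ge0$ and $\max(j,J)\le j''<j_*$,
\begin{equation}\label{eq.ms1}
\mu\big(\cS_j^2M_{j''}^2/\Theta_j\big)\ll4^{-j}(j+1)H_j/y_{j''}.
\end{equation}
For $J\le j\le j_*$,
\begin{equation}\label{eq.ms2}
\mu\big(\cS_j^2M_j^2/\Theta_j\big)^{1/2}\ll(y_j/N)^{0.95}.
\end{equation}
\end{lemma}

\begin{proof}
Let $c(l)$ be multiplicative and supported on squarefree integers, with $c(p)=\sqrt{1+\chi(p)}-1$. For $J\le j'<j_*$ put
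\[
\nu_{j'}(m)=\sum_{\substack{l\mid m\\ p\mid l\Rightarrow p\le e^{y_{j'}}}}c(l)\,\phi\Big(\frac{\log l}{D_{j'}}\Big),
\]
and put $\nu_{j_*}=1$. Since $\mathbf 1_{p\mid m}=1-\leg mp^2$, this is a Dirichlet polynomial, and $[\nu_{j'}]\ll e^{9D_{j'}}$ for $j'<j_*$. On $\cE_{j'}$ the cutoff $\phi$ has no effect, so $r(m)\le\nu_{j'}(m)^22^{\omega(y_{j'})}$ there when $m\le2X$. Write $j_0=\max(j,J)$. Lemma \ref{lem.weight} now gives, for $F\ge0$,
\begin{equation}\label{eq.majorant}
\mu(F/\Theta_j)\ll\sum_{j_0\le j'\le j_*}2^{j_0-j'}\,\frac1X\sum_mW\Big(\frac mX\Big)\nu_{j'}(m)^2F(m).
\end{equation}

To prove \eqref{eq.ms1} we first remove the supremum. Fix a smooth $\psi_0$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. Put $\psi_\theta(u)=\br\theta^{-I}\psi_0(x)e^{i\theta x}$, where $x=(N-u)/H_j$. Fourier inversion in $x$ gives
\[
\cS_j(m)^2\ll4^{-j}\int|S_m(\psi_\theta)|^2\br\theta^{-2}\,d\theta .
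\]
Next apply \eqref{eq.twisted} with $w=\psi_\theta$, $H=H_j/4$ and $P=M_{j''}^2\nu_{j'}^2$. For large $J$ we have $[P]\ll e^{1018D_{j_0}}\le e^{H_j/50}$. Since $H_j>N^{1/50}$, the error term is $o(1)$.

It remains to show that
\[
\bE_0|S(\psi_\theta)M_{j''}\nu_{j'}|^2\ll(j+1)H_j/y_{j''}.
\]
For $j'=j_*$ this is Lemma \ref{lem.piece}. For $j'<j_*$, Fourier inversion and Cauchy--Schwarz give
\[
\nu_{j'}^2\ll\int|\tilde\phi(i\tau)|\,\Pi_\tau\,d\tau,\qquad \Pi_\tau=\prod_{\substack{p\le e^{y_{j'}}\\ \bX(p)=0}}\big|1+c(p)p^{-i\tau/D_{j'}}\big|^2 .
\]
Each factor is at most $4$, and equals $1+\chi(p)+O(\min(1,|\tau|(\log p)/D_{j'}))$. Therefore $\bE_0\Pi_\tau\ll\br\tau^{O(1)}$. Weighting by $\Pi_\tau/\bE_0\Pi_\tau$ produces a balanced model with $\delta_p\le4/(p-1)$. Lemma \ref{lem.piece} in this model proves \eqref{eq.ms1}.

For $j<j_*$, the bound \eqref{eq.ms2} follows from \eqref{eq.ms1}, because $H_j/y_j=2^{j/100}$ and $y_j/N=2^{-1.01j}$. For $j=j_*$ we use \eqref{eq.window}. By \eqref{eq.V}, the coefficients $c(\alpha,\theta)$ of $w_m(1-\Phi_{j_*-1})$ vanish for $\alpha<N-3N^{1/50}$. They are
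\[
\ll ZN^{-49/50}\min(1,e^{N-\alpha})\br\theta^{-I},
\]
uniformly in regular $m$. By \eqref{eq.majorant}, Minkowski's inequality and \eqref{eq.Li}, the left side of \eqref{eq.ms2} is $\ll ZN^{-0.96}\ll N^{-0.95}$.
\end{proof}

For $j\le K$ we take $j''=K$ in \eqref{eq.ms1}. Since $1/y_K\asymp\cU/y_J$, Cauchy--Schwarz gives, for every set $\cC$,
\begin{equation}\label{eq.CS}
\mu\big(\cS_jM|U|\mathbf 1_{\cC}\big)\ll\cU\,2^{-j}\Big(\frac{(j+1)H_j}{y_J}\Big)^{1/2}\mu'(\Theta_j\mathbf 1_{\cC})^{1/2}.
\end{equation}

\subsection{The contribution of $j<J$}
Summing \eqref{eq.CS} over $j<J$ and using \eqref{eq.Theta}, we obtain \eqref{eq.head}. The same bound, with $\cC$ the set of all $m$, shows that the first term of \eqref{eq.decomp} contributes $O_J(\cU Z/N)=o(\cU)$ to \eqref{eq.tail}.

\subsection{The contribution of $J\le j\le K$}
Here $H_j/y_J=2^{1.01J-j}$ and $\mu'(\Theta_j)\ll2^{1.01j}$. By \eqref{eq.CS},
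\[
\sum_{J\le j\le K}\mu\big(\cS_jM|U|\big)\ll\cU\,2^{0.505J}\sum_{j\ge J}j^{1/2}2^{-0.995j}\ll\cU\,2^{-J/3}.
\]

\subsection{The contribution of $j>K$}
For $K<j\le j_*$ put $\varrho_j=y_K/y_j$, so that $\varrho_j\ge2^{j-K}$. Let $\cB$ consist of the irregular $m$, together with those $m$ for which one of the conditions
\begin{equation}\label{eq.good}
m\in\cE_j,\qquad 2^{\omega(y_j,y_K)/2}\le2^{K/4}\varrho_j^{0.36},\qquad |T_jT_j^+|\ge\tfrac12,\qquad (T_KT_j^+)^2\le2^{K/200}\varrho_j^{0.0108}
\end{equation}
fails for some such $j$.

We bound $\mu'(\cB)$. The irregular $m$ contribute $o(1)$, by Cauchy--Schwarz and $\mu(U^4)\ll_K1$. The first condition is covered by \eqref{eq.anatomy}. For the second we use \eqref{eq.anatomy} with $z=2^{1/50}<1.014$. By Markov's inequality, it fails on a set of measure $\ll2^{-K/100}\varrho_j^{0.014-0.0144}$.

For the last two conditions we pass to the model $\bE_1$ by Lemma \ref{lem.typeI}, with error $O(X^{-1/4})$ for large $J$. In the model, $U$ is independent of $T_K$, $T_j$ and $T_j^+$, and $\bE_1U^2\ll\cU$. So Lemma \ref{lem.trunc}, \eqref{eq.product} and Lemma \ref{lem.euler} give
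\[
\mu'\big((T_jT_j^+-1)^2\big)\ll2^{-j/100},\qquad \mu'\big((T_KT_j^+)^2\big)\ll\bE_1F_{y_j,y_K}^{-1/50}\ll\varrho_j^{0.0102}.
\]
These two conditions therefore fail on sets of measure $O(2^{-j/100})$ and $O(2^{-K/200}\varrho_j^{-0.0006})$. Summing over $j$, we obtain $\mu'(\cB)\ll2^{-K/200}+o(1)$.

For $m\notin\cB$, the conditions \eqref{eq.good} give
\[
M\le2^{100}(T_KT_j^+)^{100}M_j\ll2^{K/4}\varrho_j^{0.54}M_j,\qquad \Theta_j^{1/2}\le2^{K/4}\varrho_j^{0.36}\,2^{\omega(y_K)/2}.
\]
Hence
\[
\cS_jM|U|\ll2^{K/2}\varrho_j^{0.9}\cdot\frac{\cS_jM_j}{\Theta_j^{1/2}}\cdot|U|\,2^{\omega(y_K)/2}.
\]
By \eqref{eq.anatomy}, $\mu(U^22^{\omega(y_K)})\ll\cU N/y_K\ll\cU^2N/y_J\le\cU^24^J$. Cauchy--Schwarz and \eqref{eq.ms2} now give
\[
\sum_{K<j\le j_*}\mu\big(\cS_jM|U|\mathbf 1_{m\notin\cB}\big)\ll\cU\,2^{J+K/2}\Big(\frac{y_K}N\Big)^{0.95}\sum_{K<j\le j_*}\varrho_j^{-0.05}\ll\cU\,2^{J-K/3}.
\]
Inserting the three contributions in \eqref{eq.decomp} proves \eqref{eq.tail}. This completes the proof of Proposition \ref{prop.tail}.

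\end{document}
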